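\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\inter}{\operatorname{int}}

\title{Entropy and the Weinstein condition in Liouville geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that topological entropy separates Weinstein from non-Weinstein Liouville geometry, once a factor $T^*S^1$ is allowed. If the Liouville flow of a Liouville domain $W$, of any dimension, has entropy less than $1$, then $W\times T^*S^1$ is Liouville homotopic to a Weinstein domain. The threshold is optimal, and Mitsumatsu's examples lie exactly on it. The Weinstein structure is stably unique: two Weinstein domains with exact symplectomorphic completions become Weinstein homotopic after one multiplication by $T^*S^1$. We also bound the entropy from below, sharply, in terms of the homology above the middle dimension. In dimension 4, it follows that every Liouville flow on a domain with disconnected boundary contains a horseshoe.
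\end{abstract}

{
\hypersetup{linkcolor=black}
\tableofcontents
}

\section{Introduction}

A Liouville domain is a compact manifold $W^{2n}$ with a 1-form $\alpha$ such that $d\alpha$ is symplectic and the vector field $Y$ given by $\iota_Yd\alpha=\alpha$ points out along $\partial W$. When $Y$ is gradient-like for a Morse function, we have a {\em Weinstein domain}, and Morse theory and Stein geometry become available \cite{ce}. Two basic problems compare these notions \cite{revisited}. The existence problem asks which Liouville domains can be deformed into Weinstein ones. The uniqueness problem asks whether Liouville homotopic Weinstein structures are Weinstein homotopic; see \cite[Problems 1.4 and 1.5]{revisited}, and \cite[Remark 1.4]{brw} for its current status.

The classical non-Weinstein examples are due to McDuff \cite{mcduff}, Geiges \cite{geiges}, Mitsumatsu \cite{mitsumatsu} and Massot-Niederkr\"uger-Wendl \cite{mnw}. They are detected by homology above the middle dimension, and they come from hyperbolic dynamics. In particular, Mitsumatsu associates a Liouville form on a thickened 3-manifold to an Anosov flow. Hozoori \cite[Theorems 1.3 and 1.12]{hoz} determined the Liouville dynamics of these examples and proved a converse. In dimension 4, a $C^1$-persistent oriented 3-dimensional skeleton which is transverse to $\ker\alpha$ carries an Anosov flow, and the domain is then one of Mitsumatsu's. This suggests that chaotic dynamics is a necessary feature of non-Weinstein geometry. A general skeleton, however, is only a compact set, and the theory of invariant manifolds does not apply to it.

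In the opposite direction, Huang \cite{huang} deformed certain Liouville domains with solenoidal skeleta into Weinstein domains. Breen-Christian \cite{bc} did so for the products of the torus bundle examples with a disk. Eliashberg-Ogawa-Yoshiyasu \cite{eoy} showed that the product of a Liouville manifold with $\mathbb{C}$ is symplectomorphic to a flexible Weinstein manifold whenever its homotopy type allows it. Multiplying by a disk discards much of the geometry. The product contains no closed exact Lagrangian, and the excess of the homological dimension over the middle dimension drops by one.

In this paper we multiply by $T^*S^1$ instead. This preserves the excess dimension, so the classical examples remain non-Weinstein, and every closed exact Lagrangian $L$ survives as $L\times S^1$. We answer both the existence and the uniqueness problem up to this stabilization. The relevant quantity is
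$$h(\alpha):=h_{\mathrm{top}}\big(Y^1|_{\Lambda}\big),\qquad \Lambda=Skel(Y)=\bigcap_{t>0}Y^{-t}(W),$$
the topological entropy of the Liouville flow $Y^t$ on its skeleton. The equation $\mathcal{L}_Y\alpha=\alpha$ fixes the time parameter, so the numerical value of $h(\alpha)$ is meaningful.

\vskip0.4cm
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Assumptions:} All manifolds, forms and maps are $C^\infty$ unless stated otherwise, and contact structures are cooriented. The completion of $W$ is denoted by $\widehat W$. Homotopies of Liouville or Weinstein domains are smooth families of compact domains. We say that a Liouville domain {\em is Weinstein} if it is Liouville homotopic to a Weinstein domain. {\em Stabilization} always means multiplication by $T^*S^1$.
}}
\vskip0.4cm

\begin{theorem}\label{exist}(Entropy criterion)
Let $(W^{2n},\alpha)$ be a Liouville domain with skeleton $\Lambda$. Then $W\times T^*S^1$ is Weinstein in each of the following cases:

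(1) $h(\alpha)<1$;

(2) the $(n+1)$-dimensional Hausdorff measure of $\Lambda$ is zero;

(3) $\Lambda$ lies in the interior of a $2n$-dimensional Weinstein domain which is exact symplectically embedded in $\widehat W$.
\end{theorem}

The main case is (1). It assumes no hyperbolicity, persistence or regularity of the skeleton, and it allows degenerate zeros as well as chaotic recurrence. The constants in (1) and (2) are optimal for every $n\geq2$. Indeed, Mitsumatsu's examples have entropy exactly $1$, whatever the Anosov flow (Section~\ref{s6}). The threshold is the first of a sequence of sharp bounds.

\begin{theorem}\label{ineq}(Entropy inequality)
If $H_{n+k}(W^{2n};\R)\neq0$ for some $k\geq1$, then $h(\alpha)\geq k$ for every Liouville domain structure $\alpha$ on $W$. For each $k$ there are examples with equality.
\end{theorem}

In dimension 4, the two features of Mitsumatsu's examples, a 3-dimensional skeleton and hyperbolic dynamics on it, therefore have counterparts in every stably non-Weinstein domain.

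\begin{corollary}\label{dim4}
Let $(W^4,\alpha)$ be a Liouville domain such that $W\times T^*S^1$ is not Weinstein, for instance a connected domain with disconnected boundary. Then its skeleton has positive 3-dimensional Hausdorff measure, $h(\alpha)\geq1$, and the Liouville flow contains a horseshoe.
\end{corollary}

This also bears on Hozoori's question of how Liouville flows differ from general volume expanding flows \cite[Question 10.1]{hoz}. On $[-1,1]_s\times N$, with $N$ closed, the vector field $s\partial_s$ expands volume, points outward and has zero entropy.

The construction behind Theorem~\ref{exist} also gives uniqueness.

\begin{theorem}\label{unique}(Stable uniqueness)
Let $W_0$ and $W_1$ be Weinstein domains which are Liouville homotopic or, more generally, have exact symplectomorphic completions. Then $W_0\times T^*S^1$ and $W_1\times T^*S^1$ are Weinstein homotopic.
\end{theorem}

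In this generality the stabilization is necessary, since Courte \cite{courte} has shown that $\partial W_0$ and $\partial W_1$ need not be diffeomorphic.

Call two Liouville domains {\em stably equivalent} if their completions become exact symplectomorphic after stabilizing each of them some number of times. Define stable Weinstein homotopy in the same way. Let $h_{st}(W)$ be the infimum of the entropy over the stable equivalence class of $W$.

\begin{corollary}\label{corr}
Forgetting the Morse function gives a 1-to-1 correspondence
$$\bigg\{\substack{\text{Weinstein domains}\\ \text{up to stable Weinstein homotopy}}\bigg\}\ \overset{\text{1-to-1}}{\longleftrightarrow}\ \bigg\{\substack{\text{Liouville domains with entropy less than }1\\ \text{up to stable equivalence}}\bigg\}.$$
Moreover, $h_{st}(W)=0$ if some stabilization of $W$ is Weinstein, and $h_{st}(W)\geq1$ otherwise. Every positive integer is a value of $h_{st}$.
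\end{corollary}

The proof of Theorem~\ref{exist}(1) has three steps. The Liouville flow multiplies action by $e^t$, while Yomdin's theory \cite{yomdin,gromov} covers the skeleton by about $e^{h(\alpha)t}$ pieces which have bounded size at time $t$. When $h(\alpha)<1$, this gives a Sard theorem, in the spirit of \cite{yomdinsard}, which moves the skeleton off any isotropic submanifold of the contactization $\widehat W\times\R$. Next, a contact handle decomposition, provided by Breen-Christian-Honda-Huang \cite{bchh}, lets us enclose the skeleton in a contact handlebody. Finally, we view $W\times T^*S^1$ as the mapping torus of a contraction of this handlebody, and we stop the recurrence by an explicit deformation.

The last step is a symplectic form of Mather's trick \cite{mather}, by which the product of a finitely dominated space with a circle has finite homotopy type; see \cite{efimov} for an analogue for dg categories. Mapping tori of contact contractions were introduced by Huang \cite{huang}, who showed that they are Weinstein for certain contractions of a Legendrian neighborhood. The creation of zeros to block a Liouville flow is also the strategy of \cite{bc}. We do not know whether the factor $T^*S^1$ can be removed from Theorem~\ref{exist}(1), or from the Liouville homotopic case of Theorem~\ref{unique}.

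\vskip0.4cm
\textbf{Organization of the paper:} Section~\ref{s2} contains the background, including the two substantial results on which the proofs rest, Theorems~\ref{handles} and \ref{yom}. In Section~\ref{s3}, we relate entropy to the size of the skeleton. In Section~\ref{s4}, we construct the deformation of a mapping torus, and in Section~\ref{s5} we deduce Theorems~\ref{exist} and \ref{unique}. Section~\ref{s6} treats sharpness and the corollaries. Section~\ref{s7} lists some open questions.

\section{Elements from Liouville geometry and smooth dynamics}\label{s2}

In this section we fix definitions and put three tools into the form in which we need them.

\subsection{Liouville domains from trapping regions}

A {\em Lyapunov function} for a vector field $Z$ on a compact set is a smooth function $\phi$, defined near this set, which satisfies on it
\begin{equation}\label{lyap}
Z\cdot\phi\geq\delta\,(|Z|^2+|d\phi|^2)
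\end{equation}
for some $\delta>0$ and some Riemannian metric. A Weinstein domain is a Liouville domain with a Morse Lyapunov function having the boundary as a regular level set. In a Weinstein homotopy, birth-death critical points are also allowed \cite{ce}.

Let $(E_a,\lambda_a)$ be a smooth family of manifolds without boundary with Liouville forms, where $a$ ranges over a cube. Let $Z$ be the fiberwise Liouville vector field on the total space. A compact subset $N$ of the total space is a {\em trapping region} if the backward trajectory of every point of $N$ stays in $N$ and meets $\inter N$. We write $N_a=N\cap E_a$.

\begin{lemma}\label{trap}
Let $N$ be a trapping region.

(a) There is a smooth family of Liouville domains $W_a\subset N_a$ whose skeleta are the maximal invariant sets $\bigcap_{t>0}Z^{-t}(N_a)$.

(b) Any two Liouville domains in $(E_a,\lambda_a)$ with the same skeleton are Liouville homotopic.

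(c) A smooth path of Lyapunov functions on the sets $N_a$, with nondegenerate or birth-death critical points, makes the corresponding path $W_a$ a Weinstein homotopy. Where the function is Morse, the Weinstein homotopy class of $W_a$ depends only on the germ of $\lambda_a$ along the skeleton.
\end{lemma}

\begin{proof}
(a) The interior of $N$ is backward invariant, so compactness gives $T>0$ with $Z^{-T}(N)\subset\inter N$. Choose a smooth $g\geq0$ which vanishes on $Z^{-T}(N)$ and is positive on $N\setminus\inter N$, and let
$$L=\int_0^Te^t\,g\circ Z^{-t}\,dt.$$
Integration by parts gives $Z\cdot L=L+g$ on $N$. The function $L$ vanishes on the maximal invariant set and is positive on $N\setminus\inter N$. For small $\epsilon>0$, the sets $W_a=N_a\cap\{L\leq\epsilon\}$ are as required.

(b) For large $t$, the map $Z^{-t}$ takes the first domain into the interior of the second. Since the skeleta agree, the region between the two boundaries is then a product foliated by trajectories.

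(c) Choose a collar coordinate $r\in(-\epsilon,0]$ with $Z=\partial_r$, and a constant $c>\max\phi$. Replace $\phi$ by $\phi+\kappa(r)(c-\phi)$, where $\kappa$ is nondecreasing, vanishes near $-\epsilon$, and satisfies $\kappa(0)=1$ and $\kappa'(0)>0$. The new function increases strictly along $Z$ in the collar and is constant on the boundary. For the last claim, note that \eqref{lyap} makes $|Z|$ and $|d\phi|$ comparable. Hence $\phi$ is Morse exactly when the zeros of $Z$ are nondegenerate. Since Lyapunov functions form a convex set, the claim follows from the proof of (b).
\end{proof}

A product of Liouville domains is a trapping region in the product of the completions, and we use the lemma to round its corners. As models for $T^*S^1$, we use the forms
\begin{equation}\label{annulus}
p(\theta)\,dw-q(\theta)\,w\,d\theta\qquad\text{with}\quad q>0,\quad p'+q>0,
\end{equation}
on $[-1,1]_w\times S^1_\theta$. They form a convex set containing the canonical form $-w\,d\theta$. Their Liouville vector fields are $(p\,\partial_\theta+qw\,\partial_w)/(p'+q)$. If $p$ has exactly two zeros, both simple, then there is a Morse Lyapunov function of the form $\rho(\theta)+w^2$. All such forms are Weinstein homotopic: first multiply $p$ by a small constant, then deform $q$ to $1$, and then move $p$. This is the standard Weinstein structure on $T^*S^1$. The length of the circle plays no role, as one sees by rescaling $\theta$ and $w$.

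\subsection{Contactizations and contact handlebodies}

The {\em contactization} of $(W,\alpha)$ is $\widehat W\times\R_w$ with the contact form $\eta=dw+\alpha$. The complete vector field
$$X=Y+w\,\partial_w$$
satisfies $\mathcal{L}_X\eta=\eta$. Its backward flow takes any compact set into any neighborhood of $\Lambda\times\{0\}$, for all sufficiently large times.

\begin{definition}
A {\em handlebody} in a contact manifold is a compact subset $H$ which is identified with $F\times[-1,1]_z$, for a Weinstein domain $(F,\alpha_F)$, by a coorientation preserving contactomorphism from a neighborhood of $H$ to an open subset of $(\widehat F\times\R,\ker(dz+\alpha_F))$.
\end{definition}

By rescaling $z$ and $\alpha_F$, any interval $[-c,c]$ may be used in place of $[-1,1]$.

Giroux \cite{giroux} proved that closed contact manifolds have ordered contact handle decompositions. We need the version with boundary.

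\begin{theorem}[Breen-Christian-Honda-Huang \cite{bchh}]\label{handles}
Let $A$ be a compact subset of a contact manifold $M^{2n+1}$ without boundary. Then $A$ lies in the interior of a compact domain $M'\subset M$ with an ordered contact handle decomposition. That is, there are a Morse function $f$ on $M'$, with $\partial M'$ as its top regular level, and a contact vector field $V$ with hyperbolic zeros, such that $f$ is a Lyapunov function for $V$, and $f$ is negative at the critical points of index at most $n$ and positive at the others and on $\partial M'$.
\end{theorem}

Here one first makes the boundary of a compact neighborhood of $A$ Weinstein convex \cite[Theorem 1.4]{bchh}. The ordered handle decomposition is the one underlying the partial open book of \cite[Corollary 1.10]{bchh}; see also \cite[Sections 1.2 and 1.4]{bhh}. For the passage between contact handles and gradient-like contact vector fields, see \cite{sackel}.

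\begin{lemma}\label{cocores}
Let $A\subset M^{2n+1}$ be as above. There is a countable union $I\subset M$ of embedded isotropic cubes such that every compact subset of $A\setminus I$ lies in the interior of a handlebody.
\end{lemma}

\begin{proof}
Take $(M',f,V)$ from Theorem~\ref{handles}, and extend $V$ to a compactly supported contact vector field on $M$. For a contact form $\eta$, write $\mathcal{L}_V\eta=\mu\eta$. At a zero of $V$, the linearization acts on $TM/\ker\eta$ by $\mu$, and its spectrum on $\ker\eta$ is invariant under $\nu\mapsto\mu-\nu$. Therefore $\mu>0$ at the zeros of index at most $n$, and $\mu<0$ at the others.

Let $I$ be the union of the unstable manifolds of the zeros in $M'$ with $\mu<0$. A vector $e$ tangent to one of them satisfies $V^{-t}_*e\to0$ as $t\to\infty$. On the other hand, $\eta(V^{-t}_*e)$ grows exponentially unless $\eta(e)=0$. So these manifolds are isotropic.

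Let $M_-=\{f\leq0\}$. Replacing $\eta$ by $e^{cf}\eta$ changes $\mu$ to $\mu+c\,V\cdot f$. Taking $c$ large, we may assume $\mu>0$ on $M_-$. Put $G=\eta(V)$, and let $R$ be the Reeb vector field. From $\iota_Vd\eta+dG=\mu\eta$ we get
$$R\cdot G=\mu,\qquad V\cdot G=\mu G.$$
Thus $F=M_-\cap\{G=0\}$ is a hypersurface transverse to $R$ and tangent to $V$. The form $\eta|_F$ is Liouville, with Liouville vector field $V/\mu$. This field has nondegenerate zeros and $f|_F$ is a Lyapunov function for it, so $F$ is a Weinstein domain. The Reeb flow thickens $F$ to a handlebody $H=F\times[-\epsilon,\epsilon]$.

The function $G$ is bounded on the invariant set $\bigcap_{t>0}V^{-t}(M_-)$, so it vanishes there by the second equation above. This set therefore lies in $\inter H$, and so does $V^{-t}(M_-)$ for large $t$. The backward trajectory of any point of $A\setminus I$ converges to a zero in $\inter M_-$. Hence any compact subset of $A\setminus I$ lies in the interior of the handlebody $V^t(H)$ for large $t$.
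\end{proof}

\subsection{Entropy and Yomdin's reparametrizations}

Let $Q=[0,1]^k$, and let $D_1\subset D_2$ be the balls of radii $1$ and $2$ about the origin of $\R^d$. Write $\|g\|_r$ for the largest of the sup norms of the derivatives of $g$ of orders $1,\dots,r$.

\begin{theorem}[Yomdin {\cite[Theorem 2.1]{yomdin}}, Gromov {\cite[Section 3]{gromov}}]\label{yom}
There is a constant $C_0=C_0(r,k,d)$ with the following property. Let $g:D_2\to\R^d$ and $\tau:Q\to D_2$ be $C^r$ maps with $\|g\|_r\leq L$, $L\geq2$, and $\|\tau\|_r\leq1$. Then $(g\tau)^{-1}(D_1)$ is covered by the images of at most $C_0L^{3k/r}$ maps $\vartheta:Q\to Q$ of class $C^r$ such that
$$\|\vartheta\|_1\leq1,\qquad g\tau\vartheta(Q)\subset D_2,\qquad\|g\tau\vartheta\|_r\leq1.$$
\end{theorem}

The exponent $3k/r$ is not optimal, but it suffices here. The next lemma is the usual iteration of this theorem.

\begin{lemma}\label{cover}
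Let $f$ be a diffeomorphism of a properly embedded submanifold $M\subset\R^d$, and let $A\subset M$ be compact with $f(A)\subset A$. Let $\tau:Q\to M$ be smooth, and let $h'>h_{\mathrm{top}}(f|_A)$. There are a constant $C$ and a compact set $A'\subset M$ such that, for infinitely many $m$, the set $\tau^{-1}(A)$ is covered by the images of at most $Ce^{h'm}$ maps $\vartheta:Q\to Q$ of class $C^1$ with
$$\|\vartheta\|_1\leq1,\qquad f^m\tau\vartheta(Q)\subset A',\qquad\|f^m\tau\vartheta\|_1\leq1.$$
\end{lemma}

\begin{proof}
Write $h'=h_{\mathrm{top}}(f|_A)+3\epsilon$. Extend $f$ to a smooth self-map of $\R^d$, and fix $L\geq2$ greater than $\max_A\|Df\|$. Choose $r$ with $L^{3k/r}\leq e^\epsilon$, and then an integer $p\geq1$ with $C_0\leq e^{\epsilon p}$. For small $\delta\in(0,1)$, the maps
$$g_x(e)=\delta^{-1}\big(f^p(x+\delta e)-f^p(x)\big),\qquad x\in A,$$
satisfy $\|g_x\|_r\leq L^p$ on $D_2$. After subdividing $Q$ into finitely many cubes and rescaling them, we may assume that $\|\tau\|_r\leq\delta$ and that $\tau(Q)$ has diameter at most $\delta$.

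Let $m=pj$. By the definition of entropy, $A$ is covered by at most $Ce^{(h'-2\epsilon)m}$ sets
$$A_x=\{y\in A:\ |f^{pi}(y)-f^{pi}(x)|<\delta\ \text{ for }0\leq i\leq j\},\qquad x\in A.$$
If $\tau(Q)$ meets $A_x$, then $\delta^{-1}(\tau-x)$ maps $Q$ into $D_2$. Starting from this map, apply Theorem~\ref{yom} successively with $g_x,g_{f^p(x)},\dots,g_{f^{p(j-1)}(x)}$. This covers $\tau^{-1}(A_x)$ by at most $(C_0L^{3kp/r})^j\leq e^{2\epsilon m}$ maps $\vartheta$. For each of them, $f^m\tau\vartheta$ has derivative at most $\delta$ and image within $2\delta$ of $A$.
\end{proof}

\section{Entropy and the size of the skeleton}\label{s3}

We now compare Lemma~\ref{cover} with the identity $(Y^m)^*\alpha=e^m\alpha$. Throughout this section, $(W^{2n},\alpha)$ is a Liouville domain with skeleton $\Lambda$.

\subsection{A Sard theorem for the action}

\begin{lemma}\label{sard}
Let $\tau:Q\to\widehat W$ and $w:Q\to\R$ be smooth maps with $dw+\tau^*\alpha=0$. Then $w(\tau^{-1}(\Lambda))$ has Hausdorff dimension at most $h(\alpha)$.
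\end{lemma}

\begin{proof}
Fix $h'>h(\alpha)$, and apply Lemma~\ref{cover} with $f=Y^1$ and $A=\Lambda$. For each of the maps $\vartheta$,
$$d(w\circ\vartheta)=-(\tau\vartheta)^*\alpha=-e^{-m}\,(Y^m\tau\vartheta)^*\alpha.$$
The last pullback is bounded independently of $m$ and $\vartheta$. So, for infinitely many $m$, the set $w(\tau^{-1}(\Lambda))$ is covered by $O(e^{h'm})$ intervals of length $O(e^{-m})$. Its Hausdorff dimension is therefore at most $h'$.
\end{proof}

\begin{proposition}\label{enclose}
Under any of the three hypotheses of Theorem~\ref{exist}, the set $\Lambda\times\{0\}$ lies in the interior of a handlebody in the contactization of $W$.
\end{proposition}

\begin{proof}
Let $I$ be given by Lemma~\ref{cocores} for $A=W\times[-1,1]$. In cases (1) and (2), we find a contactomorphism which takes $\Lambda\times\{0\}$ into $A\setminus I$. We can then pull back the handlebody provided by that lemma.

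(1) Apply Lemma~\ref{sard} to each cube of $I$. Since $h(\alpha)<1$, the set of $c$ for which $\Lambda\times\{c\}$ meets $I$ has measure zero. So a translation $w\mapsto w+c$ works for almost every $c\in(-1,1)$.

(2) Choose compactly supported contact vector fields $V_1,\dots,V_d$ which span the tangent space at every point of $A$. For $a\in\R^d$, let $g_a=V_1^{a_1}\circ\dots\circ V_d^{a_d}$. For $a$ in a small open ball $D$ about $0$, the map $a\mapsto g_a(y)$ is a submersion for each $y\in A$, and $g_a(\Lambda\times\{0\})\subset A$. If $S$ is a submanifold of dimension at most $n$, then
$$\{(a,y)\in D\times\inter A:\ g_a(y)\in S\}$$
is a manifold. Its projection to $\inter A$ is a submersion with fibers of dimension at most $d-n-1$. The part over $\Lambda\times\{0\}$ is thus a countable union of Lipschitz images of subsets of $\Lambda\times[0,1]^{d-n-1}$. This product has zero $d$-dimensional Hausdorff measure, so that part projects to a null set in $D$. Since $I$ is covered by countably many such $S$, almost every $g_a$ works.

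(3) Let $F\subset\widehat W$ be the Weinstein domain, with $\alpha_F=\alpha+df$. In the coordinate $z=w-f$, we have $\eta=dz+\alpha_F$. Take $H=F\times\{|z|\leq c\}$ with $c>\max|f|$.
\end{proof}

\subsection{Homology above the middle dimension}

The same comparison, applied in backward time, gives the inequality in Theorem~\ref{ineq}.

\begin{proposition}\label{homology}
If $k\geq1$ and $h(\alpha)<k$, then $H_{n+k}(W;\R)=0$.
\end{proposition}

\begin{proof}
We may assume $k\leq n$. Let $\Omega$ be a closed $(n+k)$-form on $\widehat W$, and let $c$ be a smooth cubical $(n+k)$-cycle in $W$. We show that $\int_c\Omega=0$. Multiplication by $(d\alpha)^k$ is a pointwise isomorphism from $(n-k)$-forms to $(n+k)$-forms, so we can write $\Omega=(d\alpha)^k\wedge\zeta$.

The map $f=Y^{-1}$ takes $W$ into itself, and all its invariant measures in $W$ are supported on $\Lambda$. By the variational principle, $h_{\mathrm{top}}(f|_W)=h(\alpha)$. Fix $h(\alpha)<h'<k$, and apply Lemma~\ref{cover} with $A=W$ to each cube $\tau$ of $c$. The images of the maps $\vartheta$ cover $Q$, and
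$$(f^m\tau\vartheta)^*\Omega=e^{-km}\,(\tau\vartheta)^*(d\alpha)^k\wedge(f^m\tau\vartheta)^*\zeta=O(e^{-km}).$$
By the area formula,
$$\int_Q|(f^m\tau)^*\Omega|\leq\sum_\vartheta\int_Q|(f^m\tau\vartheta)^*\Omega|=O(e^{(h'-k)m}).$$
The integral of $\Omega$ over $f^m(c)$ does not depend on $m$, so it vanishes.
\end{proof}

\section{Mapping tori of contact contractions}\label{s4}

In this section we show that a Liouville flow which passes through a handlebody can be made gradient-like. We work with two handlebodies at once. One is enough for existence, and switching from one to the other will give uniqueness.

\subsection{Stabilization as a mapping torus}

Let $M$ be a manifold without boundary with a contact form $\eta$. Let $\ell>0$, and let $\psi$ be a diffeomorphism of $M$ with $\psi^*\eta=e^{-\ell}\eta$. Take two copies $P_0,P_1$ of $([0,\ell]_s\times M,e^s\eta)$. For $j=0,1$, glue the end $s=0$ of $P_j$ to the end $s=\ell$ of $P_{1-j}$ using the map
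$$(s,y)\mapsto(s+\ell,\psi(y)),$$
which preserves $e^s\eta$. The result is a manifold $E(\psi)$ with a Liouville form, whose Liouville vector field is $\partial_s$. If $H_0,H_1\subset M$ are compact and
\begin{equation}\label{contraction}
\psi(H_0\cup H_1)\subset\inter H_0\cap\inter H_1,
\end{equation}
then the union $N$ of the two sets $[0,\ell]\times H_j\subset P_j$ is a trapping region.

\begin{lemma}\label{product}
Let $(M,\eta)$ be the contactization of $(W,\alpha)$, and let $\psi=X^{-\ell}$. The maps
\begin{equation}\label{ident}
P_j\ni(s,y)\longmapsto\big(X^s(y),\ j\ell+s\big)\in M\times(\R/2\ell\Z)_\theta
\end{equation}
identify $E(\psi)$ with $\widehat W\times\R\times S^1$, equipped with $\alpha+dw-w\,d\theta$. If \eqref{contraction} holds and $\Lambda\times\{0\}\subset H_0\cap H_1$, then the Liouville domain determined by $N$ is Liouville homotopic to $W\times T^*S^1$.
\end{lemma}

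\begin{proof}
The maps are compatible with the gluing. The form $\eta-w\,d\theta$ vanishes on $X+\partial_\theta$, and $(X^s)^*\eta=e^s\eta$. So its pullback is $e^s\eta$. The largest compact invariant set of $X+\partial_\theta$ is $\Lambda\times\{0\}\times S^1$, and this set lies in $N$. Since $dw-w\,d\theta$ is one of the forms \eqref{annulus}, Lemma~\ref{trap}(b) applies.
\end{proof}

\subsection{Stopping the flow in a slab}

Fix a smooth function $\beta:\R\to[0,2]$, supported in $(-2,2)$, with $\beta(\sigma)=2-\sigma^2$ near $[-1,1]$ and $\beta<1$ outside $[-1,1]$. Fix a smooth $\gamma\geq0$, supported in $(-3,3)$, with $\gamma\geq|\beta'|+2$ on $[-2,2]$. For $u\in[0,1]$, let
$$b_u=1-u\beta,\qquad D_u=b_u+b_u'+u\gamma=1+u(\gamma-\beta-\beta')\geq1.$$
The zeros of $b_u$ lie in $[-1,1]$, where $b_u=1-2u+u\sigma^2$. There are none for $u<\frac12$. A double zero appears at $u=\frac12$, and it splits into two simple zeros for $u>\frac12$.

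\begin{lemma}\label{slab}
Let $(F^{2n},\alpha_F)$ be a Liouville domain with Liouville vector field $Y_F$. On $\R_\sigma\times\widehat F\times\R_z$, the form
$$\lambda_u=e^\sigma\big(\alpha_F+b_u(\sigma)\,dz-u\gamma(\sigma)\,z\,d\sigma\big)$$
is Liouville. It equals $e^\sigma(dz+\alpha_F)$ if $u=0$ or $\sigma\notin\operatorname{supp}\gamma$. Its Liouville vector field is
\begin{equation}\label{field}
Z_u=\frac{1}{D_u}\Big(b_u\,\partial_\sigma+u(\gamma-\beta')\,Y_F+u\gamma\,z\,\partial_z\Big).
\end{equation}
The coefficients of $Y_F$ and $z\,\partial_z$ are nonnegative everywhere, and positive at the zeros of $b_u$.
\end{lemma}

\begin{proof}
We compute
$$d\lambda_u=e^\sigma\big(d\alpha_F+d\sigma\wedge\alpha_F+D_u\,d\sigma\wedge dz\big).$$
Its top power is a positive multiple of $D_u\,d\sigma\wedge dz\wedge(d\alpha_F)^n$, so it is symplectic. Since $\alpha_F(Y_F)=0$, its contraction with $a_1\partial_\sigma+a_2Y_F+a_3z\,\partial_z$ is
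$$e^\sigma\big((a_1+a_2)\,\alpha_F+D_ua_1\,dz-D_ua_3\,z\,d\sigma\big).$$
Equating this with $\lambda_u$ gives \eqref{field}. The signs follow from the choice of $\gamma$, together with the fact that $u\geq\frac12$ and $|\sigma|\leq1$ at a zero of $b_u$.
\end{proof}

The coefficient of $\partial_\sigma$ changes sign, so trajectories no longer cross the slab when $u\geq\frac12$. The other two coefficients keep backward trajectories inside $F\times[-1,1]$. For this reason, we will not need to cut off the deformation near the boundary of a handlebody.

\subsection{A three-parameter family of Liouville domains}\label{s43}

Let $H_j=F_j\times[-1,1]$, $j=0,1$, be handlebodies in $(M,\eta)$. On an open neighborhood $U_j$ of $H_j$, write
$$\eta=e^{g_j}(dz+\alpha_{F_j}),$$
where $g_j$ is a compactly supported function on $M$. Suppose that
\begin{equation}\label{long}
\ell>6\,(3+\max|g_j|)\qquad\text{for }j=0,1.
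\end{equation}
Let $\psi_v$, $v\in[0,1]$, be a smooth family of diffeomorphisms of $M$ satisfying $\psi_v^*\eta=e^{-\ell}\eta$ and \eqref{contraction}.

On $P_j$, set $\sigma=s+g_j(y)-\ell/2$. The slab $S_j=\{|\sigma|\leq3\}$ lies in the middle third of $P_j$. Over $U_j$ we have $e^s\eta=e^{\ell/2}\lambda_0$, in the notation of Lemma~\ref{slab}. Remove from $E(\psi_v)$ the closed sets $S_j\cap\{y\notin U_j\}$, which are disjoint from $N$. On what remains of $S_j$, replace the Liouville form by $e^{\ell/2}\lambda_{u_j}$. This gives a smooth family of manifolds with Liouville forms, parametrized by $(v,u_0,u_1)\in[0,1]^3$. We denote their Liouville vector fields by $Z$.

\begin{proposition}\label{cube}
The sets $N$ form a trapping region for this family, and so determine a smooth family of Liouville domains $W(v,u_0,u_1)$. Where $\max(u_0,u_1)\geq\frac34$, they carry a smooth family of Lyapunov functions. These functions are Morse, except for births and deaths when $u_0$ or $u_1$ crosses $\frac12$.
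\end{proposition}

\begin{proof}
{\em Trapping.} Follow a backward trajectory starting in $[0,\ell]\times H_j$. By \eqref{field}, its $H_j$-component moves by the backward flows of $Y_{F_j}$ and $z\,\partial_z$, with nonnegative speeds. So it stays in $H_j$. The coordinate $\sigma$ obeys the autonomous equation $\dot\sigma=-b_{u_j}/D_{u_j}$, whose right hand side is $-1$ outside the slab. There are two possibilities. If the trajectory reaches $s=0$, then it continues in $(0,\ell)\times\inter H_{1-j}$, by \eqref{contraction}. Otherwise $\sigma$ converges to a zero of $b_{u_j}$. Both speeds are then eventually positive, and the trajectory enters $(0,\ell)\times\inter H_j$. In either case it meets the interior of $N$ in the total space of the family.

{\em A map to the circle.} Choose $\chi_0:[0,\ell]\to[0,1]$, equal to $1$ on the middle third and to $0$ near the ends, with $|\chi_0'|\leq4/\ell$. Define $\Theta:E(\psi_v)\to\R/2\ell\Z$ by
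$$\Theta=j\ell+s+\chi_0(s)\,g_j(y)\qquad\text{on }P_j.$$
By \eqref{long}, we have $\partial_s\Theta>0$. On $S_j$, the function $\Theta$ differs from $\sigma$ by a constant, so $S_j$ is the preimage of an arc with coordinate $\sigma$. Let $b$ be the function on the circle which equals $b_{u_j}$ on the $j$-th arc and $1$ elsewhere. Then
$$Z\cdot\Theta=a\;b(\Theta)$$
for a positive smooth function $a$, which equals $1/D_{u_j}$ on $S_j$.

Now assume $\max(u_0,u_1)\geq\frac34$, so that $b$ takes both signs. The integral $\int be^{-\kappa b}\,d\theta$ has negative derivative in $\kappa$, and runs from $+\infty$ to $-\infty$. It therefore vanishes for a unique $\kappa$, which depends smoothly on the parameters. For this $\kappa$, let $\rho$ be the function on the circle with $\rho'=be^{-\kappa b}$ and $\rho(0)=0$.

{\em The Lyapunov function.} Let $\phi_j$ be the Morse Lyapunov function of $F_j$. Let $\chi$ be supported in $(-3,3)$ and equal to $1$ near $[-1,1]$. For a constant $K\geq1$, define
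$$\phi=K\rho(\Theta)+\sum_{j=0,1}\chi(\sigma)\,(\phi_j+z^2),$$
where the $j$-th summand is supported in $S_j$. The set $\{b(\Theta)=0\}$ has a neighborhood in $N$, independent of $K$, on which
$$Z\cdot\phi=\frac{1}{D_{u_j}}\Big(Ke^{-\kappa b}\,b^2+u_j(\gamma-\beta')\,Y_{F_j}\cdot\phi_j+2u_j\gamma\,z^2\Big)$$
and the coefficients $u_j(\gamma-\beta')$ and $u_j\gamma$ are bounded away from zero. There, $Z\cdot\phi$ is bounded below by a positive multiple of
$$b^2+|Y_{F_j}|^2+|d\phi_j|^2+z^2,$$
while $|Z|^2+|d\phi|^2$ is bounded above by a multiple of the same expression. So \eqref{lyap} holds on this neighborhood. Outside it, $Z\cdot\rho(\Theta)=ae^{-\kappa b}b^2$ has a positive lower bound, uniformly in the parameters, by compactness. For large $K$ we get $Z\cdot\phi>0$ there, and \eqref{lyap} holds on all of $N$.

The critical points of $\phi$ in $N$ are the points of $S_j$ where $b=0$, $d\phi_j=0$ and $z=0$. Near them, $\phi$ is the sum of the functions $K\rho$, $\phi_j$ and $z^2$ of separate variables. Since $\rho'$ is a positive multiple of $1-2u_j+u_j\sigma^2$, they are nondegenerate for $u_j>\frac12$ and of birth-death type for $u_j=\frac12$.
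\end{proof}

\section{Existence and uniqueness of stable Weinstein structures}\label{s5}

Both main theorems now follow by moving along edges of the cube in Proposition~\ref{cube}.

\begin{proof}[Proof of Theorem~\ref{exist}]
Let $M$ be the contactization of $W$. By Proposition~\ref{enclose}, there is a handlebody $H\subset M$ with $\Lambda\times\{0\}\subset\inter H$. Take $H_0=H_1=H$ and $\psi_v=X^{-\ell}$. For large $\ell$, both \eqref{contraction} and \eqref{long} hold. By Lemma~\ref{product}, the domain $W(0,0,0)$ is Liouville homotopic to $W\times T^*S^1$. The family $W(0,u,0)$ is a Liouville homotopy from it to $W(0,1,0)$. The latter is a Weinstein domain, by Proposition~\ref{cube} and Lemma~\ref{trap}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unique}]
Liouville homotopic domains have exact symplectomorphic completions \cite[Proposition 11.8]{ce}. So in either case we may identify $\widehat W_0$ with $\widehat W_1$ in such a way that $\alpha_1=\alpha_0+df$. The two contactizations then become a single manifold $(M,\eta)$, with
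$$\eta=dw_0+\alpha_0=dw_1+\alpha_1,\qquad w_1=w_0-f.$$
Each of the two product structures gives a complete vector field $X_j=Y_j+w_j\partial_{w_j}$ with $\mathcal{L}_{X_j}\eta=\eta$. The handlebodies
$$H_j(t)=X_j^t\big(W_j\times\{|w_j|\leq1\}\big)$$
are backward invariant under $X_j$, and their interiors exhaust $M$ as $t\to\infty$.

Choose $t_0>0$ with $H_1(0)\subset H_0(t_0)$. Then choose $t_1$ so large that both $H_j:=H_j(t_1)$ contain $H_0(t_0)$ in their interiors. Let
$$\psi_v=X_0^{-(1-v)\ell}\circ X_1^{-v\ell}.$$
We claim that $\psi_v(H_0\cup H_1)\subset H_0(t_0)$ for all $v$, if $\ell$ is large. For $v\geq\frac12$, the map $X_1^{-v\ell}$ takes $H_0\cup H_1$ into $H_1(0)\subset H_0(t_0)$, and the backward flow of $X_0$ keeps it in $H_0(t_0)$. For $v\leq\frac12$, the set $X_1^{-v\ell}(H_0\cup H_1)$ lies in a compact set independent of $v$ and $\ell$. The backward flow of $X_0$ for time at least $\ell/2$ takes this compact set into $H_0(t_0)$. This proves the claim, so Proposition~\ref{cube} applies for large $\ell$. By Lemma~\ref{trap}(c), the edge path
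$$(0,1,0)\longrightarrow(0,1,1)\longrightarrow(1,1,1)\longrightarrow(1,0,1)$$
is a Weinstein homotopy.

It remains to identify its ends. At $(0,1,0)$, we have $\psi_0=X_0^{-\ell}$, and only the slab $S_0$ is modified. The handlebody coordinates on $H_0$ are given by $y=X_0^{t_1}(x,z)$, so $F_0=W_0$ and $g_0=t_1$ near $H_0$. Under \eqref{ident}, the point $(s,y)$ goes to
$$\big(Y_0^{s+t_1}(x),\ w=e^{s+t_1}z,\ \theta=s\big).$$
Since $e^{\ell/2+\sigma}=e^{s+t_1}$, the form $e^{\ell/2}\lambda_u$ becomes
\begin{equation}\label{split}
\alpha_0+b_u\,dw-(b_u+u\gamma)\,w\,d\theta.
\end{equation}
Here $b_u$ and $\gamma$ are evaluated at $\theta+t_1-\ell/2$, and they are extended by $1$ and $0$ outside the slab. This is the product of $\alpha_0$ with a form of type \eqref{annulus}, for which $q=b_u+u\gamma\geq1$ and $p'+q=D_u$. For $u=1$, the function $p=b_1$ has exactly two zeros, both simple. The maximal invariant subset of $N$ is the product skeleton. By Lemma~\ref{trap}(c), the domain $W(0,1,0)$ is Weinstein homotopic to $W_0\times T^*S^1$. The same argument with $X_1$ and $S_1$ identifies $W(1,0,1)$ with $W_1\times T^*S^1$.
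\end{proof}

\begin{remark}
Suppose that the two Weinstein structures are joined by a Liouville homotopy $\alpha_v$ on a single manifold $W$. Then the Weinstein homotopy can be taken on the manifold $W\times T^*S^1$ itself, with no diffeomorphism at the end. To see this, identify the completions so that $\alpha_v=\alpha_0+df_v$ \cite[Proposition 11.8]{ce}, define $X_v$ as above, and use $\psi_v=X_v^{-\ell}$. By compactness of the parameter interval, \eqref{contraction} holds if first $t_1$ and then $\ell$ is chosen large. By \eqref{ident} and \eqref{split}, the family over the edge path
$$(0,1,0)\longrightarrow(0,0,0)\longrightarrow(1,0,0)\longrightarrow(1,0,1)$$
is the product of $(W,\alpha_v)$ with a family of annuli. This trivializes the bundle of domains over the path. The trivialization extends over the cube, which deformation retracts onto the path.
\end{remark}

\section{Mitsumatsu's examples and the threshold}\label{s6}

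In this section we show that our bounds are attained, and we prove the two corollaries.

\subsection{Sharpness}\label{s61}

Let $A\in SL_2(\Z)$ have eigenvalues $e^{\pm T}$, with $T>0$. Let $dx,dy$ be nonzero linear forms on $\mathbb{T}^2$ with $A^*dx=e^{-T}dx$ and $A^*dy=e^Tdy$. Let $N_A$ be the quotient of $\mathbb{T}^2\times\R_t$ by $(p,t+T)\sim(Ap,t)$. The torus bundle example of Geiges and Mitsumatsu is
$$W_A=[-1,1]_s\times N_A,\qquad\alpha=e^t\,dy+se^{-t}\,dx,\qquad Y=\partial_t+2s\,\partial_s.$$
Its skeleton is $\{0\}\times N_A$. The return map to a fiber is $A$, which has entropy $T$, and the return time is $T$. Hence $h(\alpha)=1$.

For $n\geq2$, the domain $W_A\times(T^*S^1)^{n-2}$ has dimension $2n$, entropy $1$, and a skeleton which is a closed orientable $(n+1)$-manifold. It has homology above the middle dimension, and so do all its stabilizations. None of them is Weinstein, since a Weinstein domain has no handles of index above the middle dimension. So (1) and (2) of Theorem~\ref{exist} are sharp.

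The product $(W_A)^k$ has dimension $4k$ and entropy $k$, and its real homology in degree $3k=2k+k$ is nonzero. Together with Proposition~\ref{homology}, this proves Theorem~\ref{ineq}.

The value $1$ is not special to torus bundles.

\begin{proposition}
The Liouville form of any Liouville interpolation system, in the sense of \cite{hoz}, which supports an Anosov 3-flow has entropy $1$. It therefore minimizes the entropy among all Liouville domain structures on the same manifold.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.3]{hoz}, the skeleton is a closed $C^1$ 3-manifold, and $Y$ restricts to a synchronized Anosov flow on it. This means that the unstable line bundle is expanded at rate exactly $1$. Ruelle's inequality \cite{ruelle} bounds the entropy of an ergodic measure by the sum of its positive Lyapunov exponents. Applied on the skeleton, it gives $h(\alpha)\leq1$. The reverse inequality and the last claim follow from Theorem~\ref{ineq}.
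\end{proof}

\subsection{Horseshoes and the entropy gap}

\begin{proof}[Proof of Corollary~\ref{dim4}]
If $W$ is connected and $\partial W$ is not, then $H_3(W;\R)\neq0$. The 6-manifold $W\times T^*S^1$ then has homology in degree 4, so it is not Weinstein. In general, the first two conclusions are given by Theorem~\ref{exist}.

By the variational principle, the flow has an ergodic measure of positive entropy on $\Lambda$. It is not supported at a zero of $Y$, so the flow direction gives a zero Lyapunov exponent. The cocycle $e^{-t/2}\,Y^t_*$ is symplectic, so the exponents are symmetric about $\frac12$. They are therefore $0$, $1$, $\chi$ and $1-\chi$ for some $\chi\leq\frac12$. Ruelle's inequality for the reversed flow forces $\chi<0$. Thus exactly one exponent vanishes. By Lian-Young's version for flows \cite{ly} of Katok's theorem \cite{katok}, a $C^2$ flow with a compactly supported ergodic measure of positive entropy and only one zero exponent has a horseshoe.
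\end{proof}

\begin{proof}[Proof of Corollary~\ref{corr}]
The invariant measures of a gradient-like flow are supported at its zeros. So Weinstein domains have entropy zero, and the map is defined. It is surjective by Theorem~\ref{exist}(1). It is injective by Theorem~\ref{unique}, applied to suitable stabilizations.

If some stabilization of $W$ is Weinstein, then $h_{st}(W)=0$. Conversely, suppose $h_{st}(W)<1$. By surjectivity, the completion of some stabilization of $W$ is exact symplectomorphic to the completion of a Weinstein domain. The latter is exhausted by Weinstein domains, so Theorem~\ref{exist}(3) shows that the next stabilization of $W$ is Weinstein.

Finally, the top degree of the real homology, minus half the dimension, is an invariant of stable equivalence. So Theorem~\ref{ineq} and Section~\ref{s61} give $h_{st}((W_A)^k)=k$.
\end{proof}

\section{Questions}\label{s7}

We end with some problems which our method leaves open.

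The circle factor serves as a slow clock. It allows the Liouville flow of $W$ to contract for a long time between two passages through a slab. In topology, Mather's trick removes Wall's finiteness obstruction, and it is not clear whether a symplectic obstruction of this kind can occur below the threshold.

\begin{question}
Is every Liouville domain with $h(\alpha)<1$ Weinstein, without stabilization?
\end{question}

The classification in \cite{hoz} assumes that the skeleton is a persistent submanifold. Minimality of the entropy is a possible replacement for this assumption.

\begin{question}
Let $N$ be a closed oriented 3-manifold, and suppose $[-1,1]\times N$ has a Liouville domain structure of entropy $1$. Does $N$ carry a taut foliation?
\end{question}

Our lower bounds for the stable entropy are all integers.

\begin{question}
Is $h_{st}(W)$ always an integer? Can it be read off from Floer theoretic invariants of $W$?
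\end{question}

\end{document}
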